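\documentclass[twoside]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\p}{\partial}

\begin{document}

\title{Algebraic Structures on Vector Bundles over Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $X$ be a smooth, connected, quasi-projective complex variety. A topological complex vector bundle on $X$ is \emph{algebraizable} if it is isomorphic to the bundle underlying an algebraic vector bundle. A cohomology class is \emph{algebraic} if it lies in the image of the cycle class map
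\[\cl\colon \CH^p(X)\to H^{2p}(X,\IZ).\]
The Chern classes of an algebraizable bundle are algebraic, and it is an old problem to decide when the converse holds. It holds in dimensions one and two, and it can fail in dimension four. We prove here that it always holds in dimension three.

On a projective threefold, the case that has remained open is rank two. This is also the one rank in which the Chern classes need not determine the topological type, so it is not enough to construct an algebraic bundle with the right Chern classes. To describe the missing invariants, we fix the determinant.

\begin{definition}
Let $L$ be a line bundle. An \emph{$L$-bundle} is a rank two complex vector bundle $E$ together with an isomorphism $\det E\to L$. Isomorphisms of $L$-bundles are required to induce the identity on $L$.
\end{definition}

Two topological $L$-bundles on a projective threefold with the same $c_2$ can differ by an element of a quotient of $H^5(X,\IZ/2)$. If that element vanishes, they can still differ by an element of a quotient of $H^6(X,\IZ/2)$. On $\IP^3$ the latter is the $\alpha$-invariant of Atiyah and Rees. On an abelian threefold there are $2^7$ topological $\cO$-bundles for each value of $c_2$. Our main result is that none of these invariants obstructs the existence of an algebraic structure. (See Section \ref{sec:proj}.)

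\begin{theorem}\label{thmA}
Let $X$ be a smooth projective threefold, $L$ an algebraic line bundle on $X$, and $c\in\CH^2(X)$. Every topological $L$-bundle with $c_2=\cl(c)$ is isomorphic to an algebraic $L$-bundle whose second Chern class in $\CH^2(X)$ is $c$.
\end{theorem}

Bundles on an open threefold can be reduced to rank two and then extended to a suitable compactification. (See Proposition \ref{extend}.) Together with the theorem of B\u anic\u a and Putinar on higher ranks recalled below, this gives the general statement.

\begin{theorem}\label{thmB}
A topological complex vector bundle on a smooth quasi-projective threefold is algebraizable if and only if its Chern classes are algebraic.
\end{theorem}

The bundles constructed for Theorem \ref{thmA} are very unstable. In general they must be unstable, by the Bogomolov inequality. If we are allowed to increase $c_2$, every topological type is also realized by a stable bundle. (See Section \ref{sec:stable}.)

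\begin{theorem}\label{thmC}
Let $X$, $L$ and $c$ be as in Theorem \ref{thmA}, and assume that some topological $L$-bundle has $c_2=\cl(c)$. Let $H$ be a very ample class, and set $H'=c_1(L)+(2n-1)H$ with $n$ sufficiently large. For all sufficiently large $k$, every topological $L$-bundle with $c_2=\cl(c+kH\cdot H')$ has an algebraic structure that is slope stable with respect to $H$.
\end{theorem}

The corresponding moduli spaces therefore have at least one connected component for each topological type.

The mechanism behind Theorem \ref{thmA} is the following. A topological $L$-bundle is determined by the zero set of a section, regarded as a framed surface. For a smooth algebraic curve the holomorphic framing is unique up to a constant, and there is nothing to vary. For a curve $C$ counted with multiplicity three, one has to choose a square root $\theta$ of a certain line bundle on $C$. Changing $\theta$ leaves the Chern classes fixed but changes the framing, just as a change of theta characteristic changes a spin structure. Because three is odd, the change is visible in the invariants modulo two. One sufficiently ample triple curve turns out to reach all of them.

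\begin{question}
Is every topological bundle of rank $m-1$ on $\IP^m$ algebraizable when $m\geq4$?
\end{question}
Our method says nothing about this, since it relies on curves having codimension two.

The case of projective surfaces is due to Schwarzenberger \cite{Sch}. Atiyah and Rees \cite{AR} treated rank two on $\IP^3$, using the bundles of Horrocks \cite{Ho}, and B\u anic\u a and Putinar \cite{BP1} extended this to rational threefolds. In \cite{BP2} they gave the topological classification on an arbitrary smooth projective threefold and proved that a bundle of rank at least three is algebraizable if its Chern classes are algebraic. In rank two they realized each admissible pair of algebraic Chern classes by some algebraic bundle. To our knowledge, the realization of all topological types with those Chern classes has been known only in special cases; see the surveys \cite{AF,ABH}. The case of affine threefolds follows from the work of Mohan Kumar and Murthy \cite{KM}, and the counterexamples in dimension four are due to Asok, Fasel and Hopkins \cite{AFH}.

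Our tools are classical. Double structures on curves are due to Ferrand \cite{F}, and they are a standard way to produce rank two bundles with prescribed Chern classes. The higher multiple structures are those of B\u anic\u a and Forster \cite{BF}. For the Euler class in twisted cohomotopy, see Crabb and James \cite{CJ}. The link between square roots and spin structures is from Atiyah \cite{At}, and the link between theta characteristics and the $\alpha$-invariant is from \cite{AR}. Stable bundles are obtained from disjoint unions of curves as in Hartshorne \cite{Ha}. What we add is the computation in Section \ref{sec:theta} of how the topological type depends on the triple structure.

\section{The Topological Classification}
\subsection{Twisted Cohomotopy}
We first put the classification of $L$-bundles in a form adapted to zero sets of sections. Let $M$ be a compact $6$-manifold, let $A$ be either $\p M$ or the empty set, and let $L$ be a complex line bundle on $M$. Set
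\[W:=\IC\oplus L.\]
This is an $L$-bundle. Let $S^W\to M$ be its fiberwise one point compactification, with fiber $S^4$. Let $\Pi(M,A)$ denote the set of homotopy classes of sections of $S^W$ that equal $\infty$ on $A$, and write $\Pi(M)=\Pi(M,\emptyset)$.

Choose a real bundle $W'$ with $W\oplus W'\cong\IR^{d}$, $d$ large. Smashing a section with the identity of $S^{W'}$ gives a based map from the relative Thom space $M^{W'}/A^{W'}$ to $S^d$. By the Freudenthal theorem the map $S^4\to\Omega^{d-4}S^d$ is $7$-connected. Since $\dim M=6$, we obtain a bijection
\[\Pi(M,A)\cong\tilde\pi^{d}(M^{W'}/A^{W'}),\]
where $\pi^*$ denotes stable cohomotopy. Thus $\Pi(M,A)$ is an abelian group, and the Thom diagonal makes it a module over the ring $\pi^0(M)$.

The first three stable stems are $\IZ$, $\IZ/2$ and $\IZ/2$, generated by $1$, $\eta$ and $\eta^2$. The Atiyah--Hirzebruch spectral sequence and the Thom isomorphism therefore give a homomorphism
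\[h\colon\Pi(M,A)\to H^4(M,A;\IZ),\]
which sends a section to the pullback of the Thom class of $W$, subgroups $F^6\subset F^5=\ker h$, and natural surjections
\begin{equation}\label{rho}
\rho_5\colon H^5(M,A;\IZ/2)\to F^5/F^6,\qquad \rho_6\colon H^6(M,A;\IZ/2)\to F^6.
\end{equation}
These are defined on the whole cohomology groups because the differentials leaving degrees $5$ and $6$ land in degree at least $7$. When $M$ is a torus and $L$ is trivial, $M$ splits stably as a wedge of spheres and the spectral sequence degenerates. Then $h$ is onto and $F^5$ has order $2^7$.

A map $g\colon M\to\IC^*$ defines the automorphism $g\oplus1$ of $W$. We write $z\mapsto g\cdot z$ for the induced action on $\Pi(M,A)$, and $\bar g\in H^1(M,\IZ/2)$ for the pullback under $g$ of the generator of $H^1(\IC^*,\IZ/2)$.

\begin{lemma}\label{action}
Let $z\in\Pi(M,A)$ and $g,g'\colon M\to\IC^*$. Then $g\cdot z-z\in F^5$, and
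\begin{align}
g\cdot z-z&\equiv\rho_5\bigl(\bar g\cup h(z)\bigr)\mod F^6,\label{lin}\\
(gg')\cdot z-g\cdot z-g'\cdot z+z&=\rho_6\bigl(\bar g\cup\bar g'\cup h(z)\bigr).\label{quad}
\end{align}
\end{lemma}
\begin{proof}
The automorphism acts only on the factor $S^2=S^{\IC}$ of $S^W$. Hence it acts on $\Pi(M,A)$ as multiplication by the class $J(g)\in\pi^0(M)$ of the map $M_+\wedge S^2\to S^2$, $(x,w)\mapsto g(x)w$. Let $[g]\in\pi^1(M)$ be the class of $g/|g|$. We have
\[J(g)=1+\eta[g].\]
Indeed, by naturality it suffices to check this for the identity map of $S^1$, where it says that the $J$-homomorphism takes the generator of $\pi_1SO(2)$ to $\eta$.

The left sides of (\ref{lin}) and (\ref{quad}) are therefore $\eta[g]z$ and $\eta[g]\eta[g']z$. The element $\eta[g]$ has filtration one and is represented in the spectral sequence for $\pi^*(M)$ by $\bar g\otimes\eta$. Both formulas now follow from the multiplicativity of the spectral sequence.
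\end{proof}

If $U$ is a compact codimension zero submanifold of a closed $6$-manifold $X$, extension of sections by $\infty$ gives a map
\[j\colon\Pi(U,\p U)\to\Pi(X).\]
It is induced by a collapse map of Thom spaces. Hence it is a homomorphism, it is compatible with $h$, $\rho_5$ and $\rho_6$, and it is additive over the components of $U$.

\subsection{The Euler Class}
Let $E$ be an $L$-bundle with a Hermitian metric. For $0\neq w\in E_x$ and $\ell\in L_x$, let $w^\ell$ be the unique vector orthogonal to $w$ with $w\wedge w^\ell=\ell$. Then
\begin{equation}\label{frame}
\Phi_w\colon\IC\oplus L_x\to E_x,\qquad(a,\ell)\mapsto aw+w^\ell,
\end{equation}
is an isomorphism that respects determinants. Fix a metric on $W$. We define a bundle $\IE$ on $S^W$ by taking the pullback of $W$ over $S^W\setminus\infty$, taking the pullback of $\IC\oplus L$ over $S^W\setminus0$, and gluing them at $w$ by $\Phi_w$. Its determinant is the pullback of $L$. The sections $w$ and $(1,0)$ fit together to a section of $\IE$ that vanishes only at $w=0$. Hence $c_2(\IE)$ is the Thom class.

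\begin{proposition}\label{class}
The map $\sigma\mapsto\sigma^*\IE$ is a bijection from $\Pi(M)$ to the set of isomorphism classes of topological $L$-bundles on $M$. Its inverse $E\mapsto e(E)$ satisfies $h(e(E))=c_2(E)$.
\end{proposition}
\begin{proof}
Isomorphism classes of $L$-bundles are homotopy classes of lifts of the classifying map of $L$ through $BU(2)\to BU(1)$. These are sections of a fibration over $M$ with fiber $BSU(2)=\mathbb H\IP^\infty$. The bundle $\IE$ gives a fiberwise map from $S^W$ to this fibration. On each fiber $\IE$ has Euler number one, so the map $S^4\to\mathbb H\IP^\infty$ generates $\pi_4$. It is therefore $7$-connected, and it induces a bijection on homotopy classes of sections over $M$. The last assertion follows from the computation of $c_2(\IE)$.
\end{proof}

We compute $e(E)$ from a section as follows. Let $X$ be a closed $6$-manifold and $s$ a section of an $L$-bundle $E$ on $X$. Suppose that the zeros of $s$ lie in the interior of a compact codimension zero submanifold $U$ that has the homotopy type of a $2$-complex. Since $SL_2(\IC)$ is $2$-connected, there is an isomorphism of $L$-bundles $\tau\colon E|_U\to W|_U$, unique up to homotopy. Let $\chi$ be a function on $U$ that equals $1$ near the zeros of $s$, is positive in the interior, and vanishes on $\p U$. Set
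\[e_U(E,s):=[\tau s/\chi]\in\Pi(U,\p U).\]
This class depends only on the restriction of $(E,s)$ to $U$. It is invariant under homotopies of $(E,s)$ that create no zeros on $\p U$, and it is compatible with shrinking $U$.

\begin{lemma}\label{local}
$e(E)=j\,e_U(E,s)$.
\end{lemma}
\begin{proof}
Let $\sigma$ be the extension of $\tau s/\chi$ by $\infty$, and give $E$ a metric for which $\tau$ is an isometry. Identify $E$ with $W$ by $\tau$ on the interior of $\{\chi=1\}$, and with $\IC\oplus L$ by $\Phi_s$ on $\{s\neq0\}$. The transition map is $\Phi_{\tau s}=\Phi_\sigma$, which is the transition map of $\sigma^*\IE$ for the same cover.
\end{proof}

Finally, let $X$ be a compact complex threefold, and let $\Sigma$ be the zero surface of a smooth transverse section of $E$. Then $TX|_\Sigma\cong T\Sigma\oplus E|_\Sigma$ as real bundles, and $\Sigma$ is oriented. Evaluating $w_2$ on $\Sigma$ gives the Schwarzenberger congruence
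\begin{equation}\label{parity}
\bigl(c_1(X)+c_1(L)\bigr)\cdot c_2(E)\equiv0\pmod2.
\end{equation}

\section{Multiple Curves}
In this section and the next, $X$ is a smooth projective threefold and $L$ is algebraic. We fix a very ample line bundle $\cO(1)$ with class $H\in\CH^1(X)$.

\subsection{Doubling and Tripling}
We construct bundles by the following theorem of Serre; see \cite[Theorem 1.1]{Ar}.

\begin{theorem}\label{serre}
Let $Z\subset X$ be a local complete intersection curve with normal bundle $N_Z$. If $\det N_Z\cong L|_Z$ and $H^2(X,L^{-1})=0$, then $Z$ is the zero scheme of a section of an algebraic $L$-bundle $E$. In particular $c_2(E)=[Z]$ in $\CH^2(X)$.
\end{theorem}

Let $C\subset X$ be a smooth connected curve with normal bundle $N$.

\begin{definition}
For $m\geq2$, an \emph{$m$-fold curve} on $C$ is a closed subscheme $Z$ supported on $C$ such that, near each point of $C$, there are generators $x,y$ of $I_C$ with $I_Z=(x^m,y)$. Its \emph{type} is the line bundle $\theta:=I_C/(I_Z+I_C^2)$.
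\end{definition}

Let $\mu$ be the kernel of the surjection $N^*\to\theta$. It is locally generated by $y$. Since $I_CI_Z=(x^{m+1},xy,y^2)$, there is a canonical exact sequence
\begin{equation}\label{conormal}
0\to\theta^m\to I_Z/I_CI_Z\to\mu\to0,
\end{equation}
whose first map sends $x^{\otimes m}$ to $x^m$. The middle term is $N_Z^*|_C$, so
\begin{equation}\label{det}
\det N_Z|_C=\theta^{1-m}\otimes\det N.
\end{equation}
We include the proof of the next lemma, which follows \cite{F} and \cite{BF}.

\begin{lemma}\label{thicken}
Let $m=2$ or $3$, and let $\theta$ be a line bundle on $C$ with $\theta^{m-1}\cong\det N\otimes L^{-1}$. Assume that $N\otimes\theta$ is globally generated and that
\[H^1(C,\theta)=H^1(C,\theta^2)=H^1(C,\theta^3\otimes\det N)=0.\]
Then there is an $m$-fold curve $Z$ on $C$ of type $\theta$ with $\det N_Z\cong L|_Z$.
\end{lemma}
\begin{proof}
A general section of a globally generated rank two bundle on a curve has no zeros. We thus obtain a surjection $I_C\to N^*\to\theta$. Its kernel is the ideal of a $2$-fold curve $Y$ of type $\theta$. If $m=2$, take $Z=Y$.

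If $m=3$, consider the sequence (\ref{conormal}) for $Y$. It splits, because
\[H^1(C,\theta^2\otimes\mu^{-1})=H^1(C,\theta^3\otimes\det N)=0.\]
Choose a retraction $I_Y/I_CI_Y\to\theta^2$, and let $I_Z$ be the kernel of the resulting map $I_Y\to\theta^2$. Locally the retraction sends $y$ to $ax^2$ for some function $a$. After replacing $y$ by $y-ax^2$, we have $I_Z=(y)+I_CI_Y=(x^3,y)$. So $Z$ is a $3$-fold curve of type $\theta$.

In both cases, the line bundle $P=\det N_Z\otimes L^{-1}$ is trivial on $C$ by (\ref{det}). The kernel of $P\to P|_C$ has a filtration with quotients $\theta^i$, $1\leq i<m$, and so its $H^1$ vanishes. A trivializing section of $P|_C$ therefore lifts to $P$, and the lift generates $P$ by Nakayama's lemma.
\end{proof}

For a fixed $C$, the global generation and vanishing hypotheses hold for every $\theta$ of sufficiently large degree. If $N$ is globally generated, it is enough that $\deg\theta$ be at least twice the genus of $C$.

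\subsection{Moving Curves}
We use Hironaka's theorem \cite{Hi} that $\CH^2(X)$ is generated by the classes of smooth curves.

\begin{lemma}\label{move}
Let $c\in\CH^2(X)$, and let $F\subset X$ be a curve, possibly empty or reducible. There are an even integer $a$ and a smooth connected curve $C$, disjoint from $F$, such that
\begin{enumerate}
\item $[C]=c+aH^2$ in $\CH^2(X)$;
\item the map $H_1(C,\IZ/2)\to H_1(X,\IZ/2)$ is surjective;
\item the genus of $C$ is greater than $\dim H_1(X,\IZ/2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first describe one move. Let $Y$ be a smooth curve, possibly disconnected, let $\epsilon=\pm1$, and let $F'$ be any curve. Take $d$ large and even, so that $I_Y(d)$ is globally generated, and let $S$ be the zero set of a general section. By Bertini's theorem, $S$ is smooth away from $Y$. It is smooth along $Y$ because the differential of the section is a general section of $N_Y^*(d)$, and so has no zeros. The surface $S$ is connected, and the only components of $F'$ that it contains are those lying in $Y$.

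For $d'$ large, the divisor $\epsilon Y+d'H|_S$ is very ample on $S$. A general member $Y'$ of its linear system is a smooth connected curve with
\[[Y']=\epsilon[Y]+dd'H^2.\]
It satisfies (2) by two applications of the Lefschetz hyperplane theorem, and it satisfies (3) by adjunction when $d'$ is large. It is not a component of $F'$. Moreover, if $Y$ and $F'$ have no common component, then $S\cap F'$ is finite and $Y'$ is disjoint from $F'$.

Now write $c=\sum\epsilon_i[Y_i]$ with $Y_i$ smooth and $\epsilon_i=\pm1$. Treat the $Y_i$ in turn, letting $F'$ be the union of $F$ and the curves obtained from the earlier ones. Apply the move to $Y_i$ with the sign $\epsilon_i$, and then apply it to the result with the sign $+1$. This produces smooth curves that are disjoint from $F$ and from one another, and whose total class is $c$ plus an even multiple of $H^2$. One more move, applied to their union with $F'=F$ and $\epsilon=1$, gives $C$.
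\end{proof}

\section{Varying $\theta$}\label{sec:theta}
\subsection{The Local Model}
Let $C\subset X$ be a smooth connected curve, and let $r\colon U\to C$ be a closed tubular neighborhood. We identify $L|_U$ smoothly with $r^*(L|_C)$, and we extend functions on $C$ to $U$ by $r$. Let $m\geq2$. Suppose we are given a \emph{smooth} line bundle $\theta$ on $C$ and a \emph{smooth} isomorphism
\[\kappa\colon\theta^{1-m}\otimes\det N\to L|_C.\]
Choose a smooth embedding $\theta^{-1}\subset N$ with quotient $Q$, and a smooth splitting $N=\theta^{-1}\oplus Q$. Regard $U$ as a disc bundle in $N$, with fiber coordinates $(\xi,\zeta)$. The isomorphism $\kappa$ makes $r^*(\theta^{-m}\oplus Q)$ an $L$-bundle, and we set
\[z_m(\theta,\kappa):=e_U\bigl(r^*(\theta^{-m}\oplus Q),\,(\xi^m,\zeta)\bigr)\in\Pi(U,\p U).\]
Embeddings of $\theta^{-1}$ in $N$ are sections of a bundle with fiber $\IC^2\setminus0$ over a real surface. Hence they exist, and any two are homotopic. The splitting and the tubular neighborhood are also unique up to homotopy. So $z_m(\theta,\kappa)$ is independent of these choices.

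The map $(\xi,\zeta)\mapsto(\xi^m,\zeta)$ has degree $m$ on each fiber. If we replace $\kappa$ by $g\kappa$, we may replace $\tau$ by $(g\oplus1)\tau$ in the definition of $e_U$. Writing $u_C$ for the Thom class of $N$, we therefore have
\begin{equation}\label{model}
h\bigl(z_m(\theta,\kappa)\bigr)=m\,u_C,\qquad z_m(\theta,g\kappa)=g\cdot z_m(\theta,\kappa).
\end{equation}

\begin{lemma}\label{compare}
Let $s$ be a section of an algebraic $L$-bundle $E$, and take $U$ sufficiently small.
\begin{enumerate}
\item If the zero scheme of $s$ near $C$ is an $m$-fold curve of type $\theta$, then $e_U(E,s)=z_m(\theta,\kappa)$, where $\kappa$ is any holomorphic isomorphism $\theta^{1-m}\otimes\det N\to L|_C$.
\item If the zero scheme of $s$ near $C$ is $C$ itself, then $e_U(E,s)$ depends only on $C$ and $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $C$ is compact and connected, two holomorphic isomorphisms between line bundles on $C$ differ by a constant, and are therefore homotopic. In case (2), the derivative of $s$ identifies $E|_C$ holomorphically with $N$, and $s$ is homotopic to the tautological section of $r^*N$. This proves (2).

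In case (1), the section $s$ identifies $E^*|_C$ with $I_Z/I_CI_Z$. Dualizing (\ref{conormal}) gives a holomorphic exact sequence
\[0\to Q\to E|_C\to\theta^{-m}\to0,\qquad Q=\mu^{-1}=N/\theta^{-1}.\]
Its determinant gives a holomorphic $\kappa$. Split the sequence smoothly, and extend the splitting to an isomorphism of $L$-bundles $E|_U\cong r^*(\theta^{-m}\oplus Q)$. Write $s=(s_1,s_2)$ accordingly.

Near a point of $C$ there is a holomorphic frame $f_1,f_2$ of $E$ in which
\[s=x^mf_1+yf_2.\]
Along $C$, the vector $f_2$ is the generator of $Q$ dual to $y$, and $f_1$ projects to $v^m$, where $v$ is the generator of $\theta^{-1}$ dual to $x$. In particular, the derivative of $s_2$ along $C$ is the projection $N\to Q$. Hence $(\xi,s_2)$ are fiber coordinates of a tubular neighborhood, and we may assume that $s_2=\zeta$.

On the set $\{s_2=0\}$ we have $y=O(|x|^m)$. Since the first component of $f_2$ vanishes on $C$, it follows that on this set
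\[s_1=x^mv^m+O(|x|^{m+1}),\qquad\xi=xv+O(|x|^2).\]
Thus $s_1=\xi^m+O(|\xi|^{m+1})$ where $\zeta=0$. For $U$ small, the homotopy $\bigl((1-t)s_1+t\xi^m,\zeta\bigr)$, $0\leq t\leq1$, therefore vanishes only on $C$. This proves (1).
\end{proof}

The next proposition is where the odd multiplicity is used.

\begin{proposition}\label{onto}
Suppose that $C$ satisfies conditions (2) and (3) of Lemma \ref{move}. Let $z\in\Pi(U,\p U)$ with $h(z)$ an odd multiple of $u_C$. As $g$ ranges over the smooth maps $C\to\IC^*$, the element
\[\Delta(g):=j(g\cdot z-z)\]
takes every value in $F^5=\ker\bigl(h\colon\Pi(X)\to H^4(X,\IZ)\bigr)$.
\end{proposition}
\begin{proof}
Let $i_!\colon H^1(C,\IZ/2)\to H^5(X,\IZ/2)$ be the Gysin map. Let $\varepsilon\in\Pi(X)$ be the image under $\rho_6$ of the class of a point, so that $F^6=\{0,\varepsilon\}$. Let $\langle\cdot,\cdot\rangle$ be the intersection form on $H^1(C,\IZ/2)$. Applying $j$ to (\ref{lin}) and (\ref{quad}) gives
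\begin{align}
\Delta(g)&\equiv\rho_5(i_!\bar g)\mod F^6,\label{D1}\\
\Delta(gg')&=\Delta(g)+\Delta(g')+\langle\bar g,\bar g'\rangle\varepsilon.\label{D2}
\end{align}
Every class in $H^1(C,\IZ/2)$ is of the form $\bar g$. By Poincar\'e duality and condition (2), $i_!$ is surjective. So (\ref{D1}) shows that the values of $\Delta$ meet every coset of $F^6$ in $F^5$. It remains to show that $\Delta(g)+\varepsilon$ is a value of $\Delta$ for each $g$.

By condition (3), the kernel of $i_!$ has more than half the dimension of $H^1(C,\IZ/2)$. It is therefore not isotropic, and we can choose $f,f'\colon C\to\IC^*$ with
\[i_!\bar f=i_!\bar f'=0,\qquad\langle\bar f,\bar f'\rangle=1.\]
Set $q(f):=\Delta(gf)-\Delta(g)=\Delta(f)+\langle\bar g,\bar f\rangle\varepsilon$, and define $q(f')$ and $q(ff')$ in the same way. By (\ref{D1}), these three elements lie in $F^6$. By (\ref{D2}),
\[q(ff')=q(f)+q(f')+\varepsilon.\]
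Hence at least one of them equals $\varepsilon$.
\end{proof}

\subsection{Projective Threefolds}\label{sec:proj}
\begin{proof}[Proof of Theorem \ref{thmA}]
Let $E$ be a topological $L$-bundle with $c_2(E)=\cl(c)$, and let $\lambda=c_1(L)\in\CH^1(X)$. Set
\[L_n:=L(-2n),\qquad c_n':=c-nH\cdot\lambda+n^2H^2.\]
Then $E(-n)$ is an $L_n$-bundle with second Chern class $\cl(c_n')$. It suffices to find one $n$ for which $E(-n)$ is isomorphic to an algebraic $L_n$-bundle with second Chern class $c_n'$.

By two applications of Lemma \ref{move}, there are disjoint smooth connected curves $C$ and $B$ with
\[[C]=c+aH^2,\qquad[B]=-c+bH^2,\]
where $a$ is even and $C$ satisfies conditions (2) and (3). Fix $t$ such that $tH-\lambda$ is very ample. For $n=2k$ we have
\begin{equation}\label{cycle}
c_n'=3[C]+2[B]+2k\,H\cdot(tH-\lambda)+2k'H^2,\qquad k'=2k^2-tk-\tfrac32a-b.
\end{equation}
Take $k$ large, so that $k'>0$ and, by Serre vanishing, $H^2(X,L_n^{-1})=0$. Choose $k$ general complete intersections of type $(H,tH-\lambda)$ and $k'$ of type $(H,H)$. These curves are smooth and connected, and they are disjoint from one another and from $C\cup B$.

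On each of these curves, and on $B$ and $C$, the degree of $\det N\otimes L_n^{-1}$ tends to infinity with $n$. The curves $B$ and $C$ do not depend on $n$. The complete intersections have globally generated normal bundles, and their genera and degrees do not depend on $n$. We can therefore fix $n$ so large that Lemma \ref{thicken}, for the line bundle $L_n$, applies with $m=2$ to $B$ and to all the complete intersections, and with $m=3$ to every square root of $\det N\otimes L_n^{-1}$ on $C$. From now on $\Pi$ is formed with $L_n$. Let $Z'$ be the union of the resulting $2$-fold curves.

By adjunction,
\[\deg(\det N\otimes L_n^{-1})|_C\equiv\bigl(c_1(X)+\lambda\bigr)\cdot(c+aH^2)\pmod2.\]
This is even, by (\ref{parity}) and because $a$ is even. Hence there are a holomorphic line bundle $\theta$ on $C$ and a holomorphic isomorphism $\kappa\colon\theta^{-2}\otimes\det N\to L_n|_C$.

Let $g\colon C\to\IC^*$ be smooth. There is a unique holomorphic structure $\theta_g$ on the smooth line bundle $\theta$ for which $g\kappa$ is holomorphic. Its local holomorphic frames are the smooth frames whose squares correspond under $g\kappa$ to holomorphic frames of $\det N\otimes L_n^{-1}$. By GAGA, $\theta_g$ is an algebraic square root of this bundle. Lemma \ref{thicken} gives a $3$-fold curve $Z_g$ on $C$ of type $\theta_g$. By Theorem \ref{serre}, the curve $Z_g\sqcup Z'$ is the zero scheme of a section of an algebraic $L_n$-bundle $E_g$. By (\ref{cycle}), $c_2(E_g)=c_n'$.

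Set $z=z_3(\theta,\kappa)$. Lemma \ref{local}, Lemma \ref{compare} and (\ref{model}) give
\[e(E_g)=j\,z_3(\theta,g\kappa)+z'=j(g\cdot z)+z',\]
where $z'$ is the sum of the local classes of the components of $Z'$. By Lemma \ref{compare}, $z'$ does not depend on $g$. Thus
\[e(E_g)=e(E_1)+\Delta(g).\]
The bundles $E(-n)$ and $E_1$ have the same $c_2$, so $e(E(-n))-e(E_1)\in F^5$. By Proposition \ref{onto}, there is a $g$ with $e(E_g)=e(E(-n))$. By Proposition \ref{class}, $E_g$ and $E(-n)$ are isomorphic as topological $L_n$-bundles.
\end{proof}

\section{Further Consequences}
\subsection{Open Threefolds}
\begin{proposition}\label{extend}
Let $E$ be a topological rank two bundle with algebraic Chern classes on a smooth quasi-projective threefold $X^\circ$. There are a smooth projective compactification $X$ of $X^\circ$ and a topological rank two bundle on $X$, with algebraic Chern classes, whose restriction to $X^\circ$ is isomorphic to $E$.
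\end{proposition}
\begin{proof}
Choose a smooth projective compactification whose boundary is a divisor. Since $c_1(E)$ is algebraic, $\det E$ is isomorphic to the restriction of an algebraic line bundle on this compactification. Blow up one point on each connected component of the boundary. Call the result $X$, and call the new boundary $D=\bigsqcup D_i$. Let $L$ be the pullback of the line bundle, twisted by the sum of the exceptional divisors. Then $E$ is an $L$-bundle on $X^\circ$. A line $\ell_i$ in the exceptional plane contained in $D_i$ satisfies $c_1(X)\cdot\ell_i=2$ and $c_1(L)\cdot\ell_i=-1$. Hence
\begin{equation}\label{odd}
\bigl\langle w_2(X)+w_2(W),\ell_i\bigr\rangle=1.
\end{equation}
Taking the closure of a cycle, we also obtain $c\in\CH^2(X)$ such that $\cl(c)$ restricts to $c_2(E)$.

Let $V=\bigsqcup V_i$ be a closed regular neighborhood of $D$ with smooth boundary, chosen so that $X_0=\overline{X\setminus V}$ is a deformation retract of $X^\circ$. By Proposition \ref{class}, $E|_{X_0}\cong\sigma_0^*\IE$ for a section $\sigma_0$ of $S^W$. Make $\sigma_0$ and its restriction to $\p X_0$ transverse to the zero section. Its zero set is then a compact oriented surface $\Sigma_0$ with a framing, that is, a real isomorphism between its normal bundle and $W|_{\Sigma_0}$. By the Pontryagin--Thom construction, this framed surface determines $\sigma_0$ up to homotopy.

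The class of $\Sigma_0$ in $H_2(X_0,\p X_0)=H_2(X,V)$ is the image of the homology class of $c$. Hence $\p\Sigma_0$ bounds a singular oriented surface in $V$. After adding a closed surface in $V$, we may assume that its union with $\Sigma_0$ represents $c$. By general position and by adding tubes, we may take the surface in $V$ to be $\bigsqcup\Sigma_i$, where each $\Sigma_i\subset V_i$ is nonempty, connected and embedded, and joins $\Sigma_0$ smoothly along its boundary.

The only obstruction to extending the framing over $\Sigma_i$, compatibly with the orientations, lies in
\[H^2(\Sigma_i,\p\Sigma_i;\pi_1SO(4))=\IZ/2.\]
It is the relative second Stiefel--Whitney class of the difference between the normal bundle and $W$. If we replace $\Sigma_i$ by its connected sum with a small displacement of $\ell_i$, the obstruction changes by the left side of (\ref{odd}). We can therefore make all the obstructions vanish.

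We obtain a closed framed surface in $X$ that extends $\Sigma_0$ and has class $c+\sum\epsilon_i[\ell_i]$, with $\epsilon_i\in\{0,1\}$. Let $\sigma$ be the corresponding section of $S^W$. Then $\sigma^*\IE$ has algebraic Chern classes. It is isomorphic to $E$ on $X_0$, and hence on $X^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Only sufficiency needs proof. A line bundle is determined topologically by $c_1$, so the case of rank one is immediate. The case of rank two follows from Proposition \ref{extend} and Theorem \ref{thmA}. If the threefold is not compact, it has the homotopy type of a complex of dimension at most $5$. Every bundle of rank at least three is then the sum of a rank two bundle and a trivial bundle, and we are in the preceding case. For rank at least three on a projective threefold, the statement is the theorem of B\u anic\u a and Putinar \cite{BP2}.
\end{proof}

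\subsection{Stable Bundles}\label{sec:stable}
\begin{proof}[Proof of Theorem \ref{thmC}]
By (\ref{rho}), the group $F^5$ is finite. So there are finitely many topological $L$-bundles with $c_2=\cl(c)$, and Theorem \ref{thmA} provides algebraic representatives $E_1,\dots,E_p$. Set $L'=L(2n)$ and $\delta=c_1(L')\cdot H^2$. Take $n$ so large that every $E_i(n)$ is globally generated, $H'=c_1(L')-H$ is very ample, and $\delta>2H^3$. Then $H^2(X,L'^{-1})=0$ by Kodaira vanishing. We form $\Pi$ with $L'$. By Proposition \ref{class}, the classes $e(E_i(n))$ make up a full fiber of $h$.

Let $Z_i$ be the smooth zero curve of a general section of $E_i(n)$. Choose general surfaces $S_l\in|H|$ and $S_l'\in|H'|$, for $1\leq l\leq k$. The curves $\Gamma_l=S_l\cap S_l'$ are smooth, they are disjoint from one another and from all the $Z_i$, and $\det N_{\Gamma_l}\cong L'|_{\Gamma_l}$. Set $Y_i=Z_i\sqcup\Gamma_1\sqcup\dots\sqcup\Gamma_k$. Theorem \ref{serre} gives algebraic $L'$-bundles $G_i$ with exact sequences
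\begin{equation}\label{koszul}
0\to\cO\to G_i\to I_{Y_i}\otimes L'\to0.
\end{equation}
By Lemma \ref{local} and Lemma \ref{compare}(2),
\[e(G_i)=e(E_i(n))+z,\]
where $z$ is independent of $i$ and $h(z)=\cl(kH\cdot H')$. Hence the classes $e(G_i)$ also make up a full fiber of $h$. The bundles $G_i(-n)$ therefore represent all the topological $L$-bundles with $c_2=\cl(c+kH\cdot H')$.

It remains to prove that $G_i$ is stable when $2kH^3>\delta$. If it is not, there is a nonzero map $P\to G_i$ from a line bundle with $c_1(P)\cdot H^2\geq\delta/2$. Such a line bundle has no nonzero map to $\cO$. So (\ref{koszul}) gives an effective divisor $T$ that contains $Y_i$ and satisfies $T\cdot H^2\leq\delta/2$. If $T$ did not contain $S_l$, then $T\cap S_l$ would be a curve containing $\Gamma_l$, and
\[T\cdot H^2\geq H\cdot\Gamma_l=\delta-H^3>\delta/2.\]
Hence $T$ contains the $k$ distinct irreducible surfaces $S_l$. This gives $kH^3\leq\delta/2$, a contradiction.
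\end{proof}

\end{document}
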